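\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\dec}{\mathsf{dec}}

\begin{document}

\title{Distance Sketches and Padded Decompositions\\ in Hereditary Graph Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A class of graphs is {\em $\alpha$-sketchable} if, for every threshold $r$, the vertices of its graphs can be given random labels of constant size from which one can tell distance at most $r$ from distance more than $\alpha r$. It is {\em sketchable} if this holds for some constant $\alpha$. Esperet, Harms and Kupavskii \cite{EHK22} asked which classes are sketchable. The case of classes closed under subgraphs was the main problem left open in their work.

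We solve this problem, and do so for all {\em hereditary} classes, which need only be closed under induced subgraphs. We prove that a hereditary class either contains every finite metric space with distortion arbitrarily close to 1, or admits padded decompositions with a constant padding parameter. In the first case the class is not sketchable. In the second case it is $120$-sketchable, and the square roots of its metrics embed in Hilbert space with bounded distortion. In particular, a class closed under subgraphs is sketchable if and only if, for some connected subcubic graph $H$, it contains no subdivision of $H$ whose paths have lengths within a factor 2 of each other.

The dichotomy extends the Klein--Plotkin--Rao theorem to classes that exclude no minor, induced minor or fat minor. It also shows that if a hereditary class fails to host all finite metrics almost isometrically, then some $n$-point metrics need distortion $\Omega(\log n)$ in it.
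\end{abstract}

\section{Introduction}
\subsection{Definitions and Motivation}

Graphs are finite, undirected and, unless stated otherwise, unweighted. We write $d_G$ for the distance in $G=(V,E)$, which is infinite between different components, and $B_G(v,\rho)$ for the set of vertices at distance at most $\rho$ from $v$. The subgraph induced by $W\subseteq V$ is $G[W]$. A class of graphs is {\em hereditary} if it is closed under induced subgraphs, and {\em monotone} if it is closed under all subgraphs.

A class $\cF$ is {\em $\alpha$-sketchable} if there is an integer $b$ with the following property. For every integer $r\ge1$ there is a decoder $\dec_r:\{0,1\}^b\times\{0,1\}^b\to\{0,1\}$, and for every $G\in\cF$ a random map $\sk:V(G)\to\{0,1\}^b$, such that for all vertices $x,y$,
\begin{align*}
d_G(x,y)\le r&\ \Longrightarrow\ \Pr[\dec_r(\sk(x),\sk(y))=1]\ge 2/3~,\\
d_G(x,y)>\alpha r&\ \Longrightarrow\ \Pr[\dec_r(\sk(x),\sk(y))=0]\ge 2/3~.
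\end{align*}
The class is {\em sketchable} if it is $\alpha$-sketchable for some $\alpha>1$. These labelings are the constant-size {\em approximate distance threshold sketches} of \cite{EHK22}. Their size $b$ may depend neither on $G$ nor on $r$.

Distance sketches are a basic primitive in streaming, communication complexity and nearest neighbor search, and it is a well-known problem to identify the metrics that have them \cite{SS02,AKR18}. Euclidean space and $\ell_1$ have constant-size sketches for every fixed $\alpha>1$ \cite{KOR00,Ind06}. Andoni, Krauthgamer and Razenshteyn \cite{AKR18} proved that for normed spaces sketching is equivalent to embedding in $\ell_{1-\eps}$. Khot and Naor \cite{KN19} showed that this equivalence fails for general metrics.

For graphs, a standard source of sketches is random partitions. Let $S\subseteq V$. A partition $\cP$ of $S$ is {\em $\Delta$-bounded in $G$} if any two vertices in the same cluster are at $d_G$-distance at most $\Delta$. Denote the cluster of $v$ by $\cP(v)$. A random $\Delta$-bounded partition is {\em $(\beta,\gamma)$-padded} if
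\[
\Pr[B_G(v,\rho)\cap S\subseteq\cP(v)]\ge e^{-\beta\rho/\Delta}\qquad\text{for all }v\in S\text{ and }0\le\rho\le\gamma\Delta~.
\]
If such a partition exists for every $\Delta>0$, we call $S$ {\em $(\beta,\gamma)$-decomposable in $G$}. When $S=V$ we apply the term to $G$ itself. The number $\beta$ is the {\em padding parameter}.

There is also an evident obstruction to sketching. A metric space $(M,d_M)$ {\em embeds in $G$ with distortion $D$} if there are a map $\varphi:M\to V$ and a scale $L>0$ such that
\[
L\cdot d_M(x,y)\le d_G(\varphi(x),\varphi(y))\le D L\cdot d_M(x,y)\qquad\text{for all }x,y\in M~.
\]
When we embed a connected graph, we mean its shortest path metric. A class is {\em universal} if for every $\eps>0$, every finite metric space embeds in some member of the class with distortion $1+\eps$. Sketching a universal class is as hard as sketching all metrics.

\subsection{Previous and Our Results}

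Klein, Plotkin and Rao \cite{KPR93} proved that every proper minor-closed class has a bounded padding parameter. For $K_p$-minor-free graphs the bound was subsequently lowered to $O(p^2)$ \cite{FT03}, to $O(p)$ \cite{AGGNT19}, and to the optimal $O(\log p)$ \cite{CF25}.

Esperet, Harms and Kupavskii \cite{EHK22} studied three kinds of constant-size sketches in monotone classes. They characterized the classes that have sketches for adjacency, and those that have sketches for each fixed exact distance threshold. For approximate thresholds (their Question 3) they obtained partial results. Excluding a minor is sufficient, and bounded expansion is necessary. On the other hand, there are non-sketchable monotone classes whose expansion grows arbitrarily slowly. They named the characterization of sketchable monotone classes as the main problem left open by their paper.

We give this characterization, for hereditary classes as well as monotone ones: {\em universality is the only obstruction}. Our main technical result is Theorem~\ref{thm:main}. It says that if a connected graph $H$ with $h$ edges does not embed with distortion $1+\eps$ in any induced subgraph of $G$, then $G$ has padding parameter $O(h\eps^{-2}\log^2(2h/\eps))$. We deduce in Theorem~\ref{thm:char} that for a hereditary class, being sketchable, being non-universal, and having a bounded padding parameter are all the same property. It is also equivalent to the embeddability of the metrics $\sqrt{d_G}$ in Hilbert space with bounded distortion. Thus an equivalence between sketching and embedding holds for hereditary graph classes, as it does for norms. Moreover, the approximation factor can always be taken to be the absolute constant $120$, and only the sketch size depends on the class. For monotone classes, Theorem~\ref{thm:mono} restates the criterion in terms of forbidden subgraphs.

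Our result also bears on a question in metric geometry. Mendel and Naor \cite{MN08} proved that for every non-universal family of host spaces, some $n$-point metrics require distortion $\Omega((\log n)^c)$, where $c>0$ depends on the family. The question whether one can always take $c=1$ is raised in \cite{Nao12}. Theorem~\ref{thm:gap} shows that one can when the hosts form a hereditary graph class.

The proof builds on the iterated breadth-first chopping of \cite{KPR93}. In that method, a piece that stays large after many chops yields a minor, with one branch set taken from each search tree. There is no upper bound on the depths of these trees. So the minor may have connections of very different lengths, and such a minor is compatible with sketchability (see the example in Section~\ref{sec:mono}).

We control the lengths by applying the theorem being proved, at a larger scale, before each chop. If the target padding parameter is $\beta$, this costs no more than the chop itself, and it confines the relevant lengths to a range of ratio $\beta$. Up to a factor $1+\eps$ there are then only $O(\eps^{-1}\log\beta)$ different lengths. A Ramsey argument shows that after $O(h\eps^{-1}\log\beta)$ chops, a piece either yields a copy of $H$ with nearly equal edge lengths, or has a net of bounded size. In the latter case we finish by clustering with exponential shifts \cite{MPX13}, at a cost logarithmic in the size of the net. The total cost depends only polylogarithmically on $\beta$, and so it is below $\beta$ once $\beta$ is large enough.

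\subsection{Related Work}

Hickingbotham, Illingworth, Micek and Walczak \cite{HIMW26} adapted iterated breadth-first search to induced minors and fat minors. They note that their argument gives padded partitions for graphs that exclude a string graph as an induced minor. Walczak \cite{Wal26} presented a proof that excluding any fixed fat minor bounds the Assouad--Nagata dimension, which in turn bounds the padding parameter \cite{NS11}. These results forbid all models of a graph, whatever their edge lengths. We forbid only the nearly equilateral ones, and this is what makes our condition necessary as well as sufficient. We do not bound the Assouad--Nagata dimension, and for minor-free graphs our bound is weaker than that of \cite{CF25}.

Filtser, Le, M\"ahlmann, Pilipczuk and Pilipczuk \cite{FLMPP26} characterized the hereditary classes that exclude shallow induced minors. There the excluded graph may depend on the depth, so the class of all subcubic graphs qualifies, although it is not sketchable \cite{EHK22}.

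\section{Padded Decompositions from an Excluded Metric}\label{sec:main}

We first prove the decomposition theorem, and derive the characterization from it in Section~\ref{sec:char}. Fix $0<\eps\le1$ and a connected graph $H$ with $h\ge1$ edges and $k\le 2h$ vertices.

Two vertex sets of $G$ {\em touch} if they intersect or are joined by an edge. For $S\subseteq V(G)$, an {\em $\eps$-model of $H$ in $(G,S)$} consists of numbers $\delta>0$ and $L\ge6\delta/\eps$, a set $B_a\subseteq V(G)$ and a vertex $x_a\in B_a\cap S$ for each $a\in V(H)$, and a set $I_e\subseteq V(G)$ for each $e\in E(H)$, such that:
\begin{itemize}
\item[(M1)] Every vertex of $B_a$ is at distance at most $\delta$ from $x_a$ in $G[B_a]$.
\item[(M2)] All the sets $B_a$ and $I_e$ are pairwise disjoint. Two of them touch only if they are $B_a$ and $I_e$, where $a$ is an endpoint of $e$.
\item[(M3)] For each edge $e=ab$, the distance between $x_a$ and $x_b$ in $G[B_a\cup I_e\cup B_b]$ lies in $[L,(1+\eps/3)L]$.
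\end{itemize}
If $X\subseteq S\cap W$, then an $\eps$-model in $(G[W],X)$ is also an $\eps$-model in $(G,S)$.

\begin{theorem}\label{thm:main}
If there is no $\eps$-model of $H$ in $(G,S)$, then $S$ is $(\beta,\eps/120)$-decomposable in $G$, where
\[
\beta=O\left(h\,\eps^{-2}\log^2(2h/\eps)\right)~.
\]
In particular, $G$ is $(\beta,\eps/120)$-decomposable if $H$ does not embed with distortion $1+\eps$ in any induced subgraph of $G$.
\end{theorem}

The second assertion follows from the first by the next observation.

\begin{observation}\label{ob:model}
Let $G'$ be the subgraph induced by the union of the sets of an $\eps$-model of $H$. Then $a\mapsto x_a$ embeds $H$ in $G'$ with distortion $1+\eps$.
\end{observation}
\begin{proof}
By (M3), $d_{G'}(x_a,x_b)\le(1+\eps/3)L\cdot d_H(a,b)$. Conversely, follow a path from $x_a$ to $x_b$ in $G'$. Suppose that it leaves a set $B_c$, and that the next such set it meets is $B_{c'}$ with $c'\ne c$. By (M2), $e=cc'$ is an edge of $H$, and the interior of this portion of the path lies in $I_e$. By (M1) and (M3), the portion has length at least $L-2\delta\ge(1-\eps/3)L$. There are at least $d_H(a,b)$ such portions, and they are edge-disjoint. Finally, $(1+\eps/3)/(1-\eps/3)\le1+\eps$ because $\eps\le1$.
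\end{proof}

\paragraph{Parameters.}
Let $\gamma=\eps/120$ and $\beta=Ch\eps^{-2}\ln^2(2h/\eps)$, where $C$ is a large absolute constant. Put
\[
q=\lceil 4\eps^{-1}\ln\beta\rceil~,\qquad t=hq~,\qquad s=\bigl(2t(\beta+1)+1\bigr)\cdot q^{qk}~.
\]
Both $t/\eps$ and $\ln(2s)$ are $O(hq^2)=O(h\eps^{-2}\ln^2\beta)$. Since $\ln\beta=O(\ln C\cdot\ln(2h/\eps))$, they are $O(\beta\cdot(\ln^2C)/C)$. We can therefore fix $C$ so that
\begin{equation}\label{eq:beta}
150\,t/\eps+40\ln(2s)\le\beta~.
\end{equation}

Call a scale $\Delta>0$ {\em good} if for every $W\subseteq V(G)$, every $X\subseteq S\cap W$ has a random partition that is $\Delta$-bounded and $(\beta,\gamma)$-padded in $G[W]$. Every $\Delta\ge|V(G)|$ is good, as we can partition $X$ by the components of $G[W]$. Every $\Delta<1/\gamma$ is good, as we can partition $X$ into singletons. We will show that a scale $\Delta\ge1/\gamma$ is good provided that all scales of size at least $2\Delta$ are good. By downward induction on $\lfloor\log_2\Delta\rfloor$, this proves the theorem.

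So fix such a $\Delta$. The hypothesis of the theorem and the induction hypothesis both pass from $(G,S)$ to $(G[W],X)$. Hence it suffices to construct the partition of $S$ in $G$. Define
\[
\delta=\lfloor\eps\Delta/24\rfloor~,\qquad\lambda=6\delta/\eps~,\qquad R=\beta\delta~.
\]
Since $\eps\Delta/24\ge5$, and $\beta\ge150/\eps$ by \eqref{eq:beta}, we have
\begin{equation}\label{eq:scales}
\delta\ge\eps\Delta/30=4\gamma\Delta~,\qquad \Delta/5\le\lambda\le\Delta/4~,\qquad\lambda\ge6\delta~,\qquad R\ge2\Delta~.
\end{equation}
In particular, the scale $R$ is good.

\paragraph{Construction.}
We maintain a collection of {\em pieces}. A piece is a pair $(X,W)$ with $\emptyset\ne X\subseteq S\cap W$, and we call $W$ its {\em host}. The sets $X$ always partition $S$, while hosts of different pieces may overlap. Initially the only piece is $(S,V(G))$. There are $t$ rounds. In each round, every current piece $(X,W)$ is processed as follows, with fresh randomness.
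\begin{enumerate}
\item Sample a partition of $X$ that is $R$-bounded and $(\beta,\gamma)$-padded in $G[W]$.
\item For each cluster $Q$ of this partition, choose a {\em root} $z\in Q$, and sample $\theta$ uniformly from $\{0,\dots,\delta-1\}$. Form the layers
\[
W^{(j)}=\{u\in W:\ \theta+j\delta\le d_{G[W]}(z,u)<\theta+(j+1)\delta\}~,\qquad j\in\mathbb{Z}~.
\]
Each pair $(Q\cap W^{(j)},W^{(j)})$ with $Q\cap W^{(j)}\neq\emptyset$ is a piece for the next round.
\end{enumerate}
The pieces left after round $t$ are called {\em final}. A set of vertices is {\em $\lambda$-separated} if its pairwise distances in $G$ exceed $\lambda$. The following lemma is the only place where the absence of a model is used. Its proof appears after the analysis of the partition.

\begin{lemma}\label{lem:net}
In every outcome of the construction, and for every final piece $(X,W)$, each $\lambda$-separated subset of $X$ has fewer than $s$ vertices.
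\end{lemma}

Lastly, we split each final piece $(X,W)$. Take a maximal $\lambda$-separated set $N\subseteq X$, and let $\kappa=2\ln(2s)/\lambda$. For $c\in N$, let the shifts $\xi_c$ be independent exponential random variables with rate $\kappa$, and let $\cE$ be the event that all of them are at most $\lambda$. We sample the shifts conditioned on $\cE$. Each $x\in X$ joins the cluster of the vertex $c\in N$ that maximizes $\xi_c-d_G(x,c)$, with ties broken by a fixed order. The clusters obtained from all final pieces form our partition $\cP$ of $S$. (For this use of truncated shifts on a net, compare \cite{Fil19}.)

\begin{observation}\label{ob:diam}
The partition $\cP$ is $\Delta$-bounded in $G$.
\end{observation}
\begin{proof}
By maximality, each $x\in X$ is within distance $\lambda$ of $N$. So the center $c$ chosen by $x$ satisfies $\xi_c-d_G(x,c)\ge-\lambda$, which gives $d_G(x,c)\le2\lambda$. Thus two vertices of a cluster are at distance at most $4\lambda\le\Delta$.
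\end{proof}

To analyze the padding we need a bound of Miller, Peng and Xu \cite[Lemma 4.4]{MPX13}. We use the sharp form recorded by Elkin and Neiman \cite{EN16}, rescaled to an arbitrary gap.

\begin{lemma}[\cite{MPX13,EN16}]\label{lem:gap}
Let $d_1,\dots,d_m$ be real numbers, $m\ge2$, and let $\xi_1,\dots,\xi_m$ be independent exponential random variables with rate $\kappa$. For every $g\ge0$, with probability at least $e^{-\kappa g}$ the maximum of the values $\xi_j-d_j$ exceeds all the other values by more than $g$.
\end{lemma}

\begin{claim}\label{claim:last}
Let $(X,W)$ be a final piece, $v\in X$ and $0\le\rho\le\lambda/4$. The last step puts all of $B_G(v,\rho)\cap X$ in one cluster with probability at least $e^{-4\kappa\rho}$.
\end{claim}
\begin{proof}
We may assume $|N|\ge2$. Let $p=e^{-2\kappa\rho}$. If the best value $\xi_c-d_G(v,c)$ at $v$ exceeds all others by more than $2\rho$, then every vertex of $B_G(v,\rho)\cap X$ chooses the same center as $v$. By Lemma~\ref{lem:gap}, for unconditioned shifts this fails with probability at most $1-p$. By Lemma~\ref{lem:net},
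\[
1-\Pr[\cE]\le s\,e^{-\kappa\lambda}=\tfrac12e^{-\kappa\lambda/2}\le p/2~.
\]
So the failure probability conditioned on $\cE$ is at most $\frac{1-p}{1-p/2}\le(1-p)(1+p)=1-p^2$.
\end{proof}

\begin{lemma}\label{lem:pad}
The partition $\cP$ is $(\beta,\gamma)$-padded.
\end{lemma}
\begin{proof}
Fix $v\in S$ and $0\le\rho\le\gamma\Delta$, so that $\rho\le\delta/4$ by \eqref{eq:scales}. Let $B=B_G(v,\rho)$. Say that $B$ is {\em intact} if the current piece $(X,W)$ with $v\in X$ satisfies $B\subseteq W$ and $B\cap S\subseteq X$. This holds initially.

Condition on any history after which $B$ is intact. A shortest path from $v$ to a vertex of $B$ stays in $B$, so $B=B_{G[W]}(v,\rho)$. Hence Step 1 puts all of $B\cap S$ in one cluster $Q$ with probability at least $e^{-\beta\rho/R}=e^{-\rho/\delta}$. Suppose it does, and let $z$ be the root of $Q$. On $B$, the function $d_{G[W]}(z,\cdot)$ takes integer values that differ by at most $2\rho$. Two given consecutive integers fall in different layers with probability $1/\delta$. So $B$ lies in a single layer with probability at least $1-2\rho/\delta\ge e^{-4\rho/\delta}$, where we used $2\rho/\delta\le1/2$. Thus $B$ stays intact during the round with probability at least $e^{-5\rho/\delta}$.

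We multiply these bounds over the $t$ rounds and apply Claim~\ref{claim:last}, to obtain
\begin{align*}
\Pr[B\cap S\subseteq\cP(v)]&\ \ge\ \exp\left(-\frac{5t\rho}{\delta}-\frac{8\rho\ln(2s)}{\lambda}\right)\\
&\stackrel{\eqref{eq:scales}}{\ge}\ \exp\left(-\frac{\rho}{\Delta}\Bigl(\frac{150\,t}{\eps}+40\ln(2s)\Bigr)\right)
\ \stackrel{\eqref{eq:beta}}{\ge}\ e^{-\beta\rho/\Delta}~.\qedhere
\end{align*}
\end{proof}

It remains to prove Lemma~\ref{lem:net}. Fix a final piece $(X,W_t)$, and let $V(G)=W_0\supseteq W_1\supseteq\dots\supseteq W_t\supseteq X$ be the hosts of the pieces from which it descends. Let $z_i$ be the root used to form $W_i$, and let $f_i=d_{G[W_{i-1}]}(z_i,\cdot)$. Then for some integer $m_i$,
\[
W_i=\{u\in W_{i-1}:\ m_i\le f_i(u)<m_i+\delta\}~.
\]
For $x\in X$, fix a shortest path $P_i(x)$ from $x$ to $z_i$ in $G[W_{i-1}]$. We identify it with its vertex set. Its length is at most $R$, because $x$ and $z_i$ were in the same cluster in Step 1 of round $i$. Write $B(x)=B_G(x,\delta)$.

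\begin{claim}\label{claim:apart}
For all $x,y\in X$ and $1\le i<j\le t$, the set $P_i(x)\setminus B(x)$ does not touch $P_j(y)$.
\end{claim}
\begin{proof}
A vertex $u\in P_i(x)\setminus B(x)$ is at least $\delta+1$ steps from $x$ along $P_i(x)$. As $x\in W_i$, we get $f_i(u)\le f_i(x)-\delta-1<m_i-1$. A vertex $w\in P_j(y)$ lies in $W_{j-1}\subseteq W_i$, so $f_i(w)\ge m_i$. Both vertices belong to $W_{i-1}$. Since $G[W_{i-1}]$ is an induced subgraph, if they were equal or adjacent in $G$ then their $f_i$-values would differ by at most 1.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:net}]
Suppose that $N\subseteq X$ is $\lambda$-separated and $|N|\ge s$. We construct an $\eps$-model of $H$ in $(G,S)$.

We first thin $N$ out, so that the paths of each vertex avoid the other vertices. For distinct $x,y\in N$, draw an arc from $x$ to $y$ if one of $P_1(x),\dots,P_t(x)$ has a vertex within $d_G$-distance $\delta+1$ of $y$. Two vertices that are this close to different members of $N$ are more than $\lambda-2\delta-2\ge\delta$ apart. So a path of length at most $R=\beta\delta$ gives rise to at most $\beta+1$ arcs, and all out-degrees are at most $t(\beta+1)$. The underlying undirected graph is therefore $2t(\beta+1)$-degenerate, and can be properly colored with $2t(\beta+1)+1$ colors. A largest color class $N'$ spans no arc, and $|N'|\ge q^{qk}$.

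Next we equalize the lengths. For distinct $x,y\in N'$ and $1\le i\le t$, let $\ell_i(x,y)$ be the distance between $x$ and $y$ in
\[
G[B(x)\cup P_i(x)\cup P_i(y)\cup B(y)]~.
\]
The two paths meet at $z_i$, so $\lambda<\ell_i(x,y)\le2R<\beta\lambda$. Since $\ln(1+\eps/3)\ge\eps/4$, we have $(1+\eps/3)^q\ge\beta$. Hence $\ell_i(x,y)$ lies in one of the $q$ intervals
\[
J_p=\bigl[\lambda(1+\eps/3)^p,\ \lambda(1+\eps/3)^{p+1}\bigr)~,\qquad 0\le p<q~.
\]
As $t=hq$, for each pair $\{x,y\}$ there is some $p$ such that $\ell_i(x,y)\in J_p$ for at least $h$ rounds $i$. Color the pair with such a $p$. By Ramsey's theorem, every $q$-coloring of the pairs of a set of size $q^{qk}$ has a monochromatic subset of size $k$. So there are distinct vertices $x_a\in N'$, for $a\in V(H)$, all of whose pairs have the same color $p$. Let $L=\lambda(1+\eps/3)^p\ge6\delta/\eps$.

Each of the $h$ edges $e=ab$ of $H$ has at least $h$ rounds $i$ with $\ell_i(x_a,x_b)\in J_p$. So we can greedily pick one such round $i(e)$ for each edge, with different edges receiving different rounds. Define
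\[
B_a=B(x_a)~,\qquad I_e=\bigl(P_{i(e)}(x_a)\cup P_{i(e)}(x_b)\bigr)\setminus(B_a\cup B_b)\quad\text{for }e=ab~.
\]
Condition (M1) holds because $B_a$ is a ball of radius $\delta$ around $x_a$, and (M3) holds by the choice of $i(e)$. For (M2) there are three kinds of pairs to check.
\begin{itemize}
\item Two different balls do not touch, since their centers are more than $\lambda>2\delta+1$ apart.
\item For $e=ab$, the set $I_e$ is disjoint from $B_a$ and $B_b$ by definition. It does not touch any other ball $B_c$, since there is no arc from $x_a$ or $x_b$ to $x_c$.
\item Let $e=ab$ and $e'$ be different edges, with $i(e)<i(e')$. Each vertex of $I_e$ lies in $P_{i(e)}(x)\setminus B(x)$ for some $x\in\{x_a,x_b\}$, and $I_{e'}$ is covered by two paths of round $i(e')$. By Claim~\ref{claim:apart}, $I_e$ and $I_{e'}$ do not touch.
\end{itemize}
We have found an $\eps$-model of $H$ in $(G,S)$, contrary to the hypothesis.
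\end{proof}

By Observation~\ref{ob:diam} and Lemma~\ref{lem:pad}, the scale $\Delta$ is good. This completes the induction and the proof of Theorem~\ref{thm:main}.

\subsection{Sketchable Hereditary Classes}\label{sec:char}

We now prove the characterization.

\begin{theorem}\label{thm:char}
For every hereditary class $\cF$, the following are equivalent.
\begin{itemize}
\item[(a)] $\cF$ is sketchable.
\item[(b)] $\cF$ is not universal.
\item[(c)] For some $\beta$, every graph in $\cF$ is $(\beta,1/120)$-decomposable.
\item[(d)] $\cF$ is $120$-sketchable.
\item[(e)] For some $D$, the metric $\sqrt{d_G}$ of every connected $G\in\cF$ embeds in Hilbert space with distortion $D$.
\end{itemize}
\end{theorem}

Besides Theorem~\ref{thm:main}, the proof uses three known arguments, which we include for completeness. The first two follow \cite{EHK22}. The third is the snowflake version \cite{LMN05} of Rao's embedding \cite{Rao99}.

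\begin{claim}\label{claim:sketch}
If all graphs in $\cF$ are $(\beta,\gamma)$-decomposable, where $0<\gamma<1$, then $\cF$ is $(1/\gamma)$-sketchable.
\end{claim}
\begin{proof}
Given $r$, sample $K=\lceil2e^{\beta\gamma}\rceil$ independent padded partitions at scale $\Delta=r/\gamma$. Give each cluster an independent uniform label from $\{1,\dots,3K\}$. The sketch of a vertex lists the labels of its $K$ clusters, and the decoder outputs 1 if the two lists agree in some position. Vertices at distance at most $r$ share a cluster in some partition with probability at least $1-(1-e^{-\beta\gamma})^K\ge1-e^{-2}$. Vertices at distance more than $\Delta$ never share a cluster, so their lists agree somewhere with probability at most $1/3$.
\end{proof}

\begin{claim}\label{claim:lower}
If $\cF$ is sketchable, then for every $D\ge1$ there is a connected graph with at least one edge that embeds in no member of $\cF$ with distortion $D$.
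\end{claim}
\begin{proof}
Let $\cF$ be $\alpha$-sketchable with $b$ bits, and suppose the claim fails for $D$. Fix an integer $g>\alpha D$. Regular graphs of every degree at least 2 and arbitrarily large girth exist \cite{ES63}. So there is a connected graph $F$ of girth more than $g$, with $n$ vertices and $m>13(bn+4^b)$ edges. Fix an order on the two endpoints of each edge.

For $A\subseteq E(F)$, let $F_A$ be obtained by replacing each edge outside $A$ with a path of length $g$. The endpoints of an edge of $F$ are at distance 1 in $F_A$ if the edge is in $A$, and at distance at least $g$ otherwise. Embed $F_A$ in some $G\in\cF$ with distortion $D$ and scale $L$, and let $r=\lfloor DL\rfloor\ge1$. In $G$, the pairs in $A$ are at distance at most $r$, and the pairs in $E(F)\setminus A$ are at distance at least $gL>\alpha r$. By averaging over the sketch of $G$, there are a labeling $V(F)\to\{0,1\}^b$ and a decoder that decide membership in $A$ correctly for at least $2m/3$ edges of $F$.

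There are $2^{bn+4^b}$ choices of a labeling and a decoder. Each of them serves at most $\sum_{j\le m/3}\binom mj\le2^{0.92m}$ sets $A$. Hence $0.08m\le bn+4^b$, which contradicts the choice of $F$.
\end{proof}

\begin{claim}\label{claim:snow}
If a connected graph $G=(V,E)$ is $(\beta,\gamma)$-decomposable, then $\sqrt{d_G}$ embeds in Hilbert space with distortion $O(e^{\beta\gamma/2}/\gamma)$.
\end{claim}
\begin{proof}
For $j\in\mathbb{Z}$, let $\cP_j$ be a padded partition at scale $2^j$, and give each of its clusters $Q$ an independent uniform bit $\sigma(Q)\in\{0,1\}$. Regard
\[
\psi_j(x)=\sigma(\cP_j(x))\cdot\min\{d_G(x,V\setminus\cP_j(x)),\,2^j\}
\]
as a vector in $L_2$ of the probability space. Let $x\ne y$ and $d=d_G(x,y)$. In every outcome we have $|\psi_j(x)-\psi_j(y)|\le\min\{d,2^j\}$, so
\[
\sum_{j\in\mathbb{Z}}2^{-j}\|\psi_j(x)-\psi_j(y)\|^2\le4d~.
\]
Now take $j$ with $2^j<d\le2^{j+1}$. Then $x$ and $y$ are in different clusters of $\cP_j$. With probability at least $e^{-\beta\gamma}/4$, the cluster of $x$ contains $B_G(x,\gamma2^j)$ and has bit 1, while the cluster of $y$ has bit 0. So the $j$-th term of the sum is at least $e^{-\beta\gamma}\gamma^2d/8$. For any fixed $x_0\in V$, the map $x\mapsto\bigoplus_j2^{-j/2}(\psi_j(x)-\psi_j(x_0))$ is the required embedding.
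\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Assume (a). By Claim~\ref{claim:lower}, some connected graph $H$ embeds in no member of $\cF$ with distortion 2. This gives (b). Since $\cF$ is hereditary, Theorem~\ref{thm:main} with $\eps=1$ also gives (c).

By Claims~\ref{claim:sketch} and~\ref{claim:snow}, (c) implies (d) and (e). Clearly (d) implies (a). Given (e), embed each component of a graph in $\cF$ with scale 1, and place the images far apart. A constant-size sketch that tells Euclidean distance at most $D\sqrt r$ from distance more than $2D\sqrt r$ \cite{KOR00,Ind06} then proves (a) with $\alpha=4D^2$.

It remains to show that (b) implies (a). By (b), there are $0<\eps\le1$ and a finite metric space $M$, with at least two points, that embeds in no member of $\cF$ with distortion $(1+\eps)^2$. Let $H$ be the graph obtained by joining every two points $x,y\in M$ by a new path of length $\lceil K\cdot d_M(x,y)\rceil$. For $K$ large enough, $M$ embeds in $H$ with distortion $1+\eps$. So $H$ embeds in no member of $\cF$ with distortion $1+\eps$. Now (a) follows from Theorem~\ref{thm:main} and Claim~\ref{claim:sketch}.
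\end{proof}

Heredity cannot be dropped. For example, the hypercubes are sketchable \cite{KOR00}, but their padding parameter is unbounded. We do not characterize the sketchable classes that are not hereditary.

\subsection{Monotone Classes}\label{sec:mono}

For monotone classes the criterion can be stated without embeddings. A graph is {\em subcubic} if its maximum degree is at most 3. A subdivision of $H$ is {\em nearly uniform} if the lengths of the paths that replace the edges of $H$ are within a factor 2 of each other.

\begin{theorem}\label{thm:mono}
A monotone class $\cF$ is sketchable if and only if there is a connected subcubic graph $H$, with at least one edge, such that no nearly uniform subdivision of $H$ belongs to $\cF$.
\end{theorem}
\begin{proof}
Suppose there is no such $H$. Then every connected subcubic graph embeds in a member of $\cF$ with distortion 2. Every connected graph on $n\ge2$ vertices embeds with distortion 3 in a connected subcubic graph: replace each vertex by a path with one vertex for each incident edge, and each edge by a path of length $n$. So all connected graphs embed in members of $\cF$ with distortion 6. By Claim~\ref{claim:lower}, $\cF$ is not sketchable.

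Now suppose that $H$ exists. By Theorem~\ref{thm:main} and Claim~\ref{claim:sketch}, it suffices to show that no $G\in\cF$ has a $(1/2)$-model of $H$. Consider such a model, and note that $\delta\le L/12$. For each edge $e=ab$, a shortest path from $x_a$ to $x_b$ in $G[B_a\cup I_e\cup B_b]$ has a subpath from $B_a$ to $B_b$ whose interior lies in $I_e$. Its length is between $L-2\delta$ and $7L/6$.

At most three of these subpaths end in any set $B_a$. In a breadth-first tree of $G[B_a]$ rooted at $x_a$, some vertex is joined to their ends by paths that meet only at that vertex. These paths have length at most $2\delta$, and may be trivial. Adding them gives a subdivision of $H$ in $G$, with all path lengths in
\[
[L-2\delta,\ 7L/6+4\delta]\subseteq[5L/6,\ 3L/2]~.
\]
This subdivision is nearly uniform, and it belongs to $\cF$ by monotonicity, a contradiction.
\end{proof}

For an example, subdivide the edges of the complete graph $K_n$ into paths of lengths $4,4^2,\dots,4^{\binom n2}$, and let $\cF$ consist of all subgraphs of these graphs, over all $n$. Every graph is a minor, an induced minor and an arbitrarily fat minor of some member of $\cF$. However, the lengths of two disjoint cycles in a member of $\cF$ differ by a factor of more than 3. So $\cF$ contains no nearly uniform subdivision of the graph formed by two triangles joined by an edge, and it is sketchable.

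When all subgraphs are taken into account, the decomposition theorem also applies to weighted graphs, with no dependence on the aspect ratio.

\begin{corollary}
Let $G$ be a graph with positive rational edge lengths. If $H$ does not embed with distortion $1+\eps$ in any subgraph of $G$, then $G$ is $(\beta,\eps/120)$-decomposable, with $\beta$ as in Theorem~\ref{thm:main}.
\end{corollary}
\begin{proof}
Scale the lengths to integers. Let $G^*$ be the unweighted graph obtained by replacing each edge with a path of the same length, and let $S=V(G)$. In an induced subgraph of $G^*$, the distances between vertices of $S$ are those of a subgraph of $G$, namely the one formed by the edges whose paths are entirely present. By Observation~\ref{ob:model}, there is no $\eps$-model of $H$ in $(G^*,S)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{A Logarithmic Distortion Gap}

Padded decompositions obstruct embeddings of expanders. So a hereditary class that misses one metric by a small margin must miss others by a large one.

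\begin{theorem}\label{thm:gap}
For every hereditary class $\cF$ that is not universal, there is $c>0$ such that for all large $n$, some $n$-point metric embeds in no member of $\cF$ with distortion less than $c\log n$.
\end{theorem}
\begin{proof}
It suffices to treat even $n$. There is an absolute constant $\eta>0$ such that for all large even $n$, some 3-regular graph $F$ on $n$ vertices has at least $\eta|A|$ edges leaving each set $A$ of at most $n/2$ vertices (see \cite{HLW06}). Suppose that $F$ embeds in $G\in\cF$ with distortion $D$ and scale $L$.

Let $u=\log_2n-3$. We may assume $D\le u/120$, as otherwise we are done. By Theorem~\ref{thm:char}, $G$ has a $(\beta,1/120)$-padded partition at scale $\Delta=Lu$, where $\beta$ depends only on $\cF$. Pull it back to $F$. Each cluster has diameter at most $u$ in $F$, so it has at most $3\cdot2^u<n/2$ vertices. Hence at least an $\eta/3$ fraction of the edges of $F$ is always cut. But each edge is cut with probability at most $1-e^{-\beta DL/\Delta}\le\beta D/u$. It follows that $D\ge\eta u/(3\beta)$.
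\end{proof}

\end{document}
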